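\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\title[Reid--Fukuda type theorem in characteristic $p$]
{Base point free theorem of Reid--Fukuda type for log canonical pairs
in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\fD}{{\mathfrak D}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\fj}{{\mathfrak j}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Nm}{\operatorname{Nm}}

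\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{say}[thm]{}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We work in characteristic $p>0$, in any dimension, with a projective lc pair
$(X,\Delta)$ which has a log resolution. We show that a nef Cartier divisor
$L$ is semi-ample as soon as $aL-(K_X+\Delta)$ is nef and log big for some
$a>0$. Log bigness can be weakened to an abundance condition on the lc
strata. In particular, a nef and abundant log canonical divisor of a klt
pair with a log resolution is semi-ample.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

We prove a base point free theorem for lc pairs of any dimension in any
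positive characteristic. Call a nef divisor $M$ on an lc pair
\emph{strictly log abundant} if $\kappa(M|_T)=\nu(M|_T)$ for every lc
stratum $T$, and $\nu(M|_{T'})<\nu(M|_T)$ for any two strata
$T'\subsetneq T$. A nef and log big divisor has this property, since then
$\kappa(M|_T)=\nu(M|_T)=\dim T$.

\begin{thm}\label{main}
Let $(X,\Delta)$ be a projective lc pair over an algebraically closed field
of characteristic $p>0$, and assume that it has a log resolution. Let $L$ be
a Cartier divisor and $a$ a positive integer such that $L$ and
$aL-(K_X+\Delta)$ are nef. Suppose that either
\begin{enumerate}
\item[(i)] $bL-(K_X+\Delta)$ is strictly log abundant for every $b\gg0$, or
\item[(ii)] $L$ is strictly log abundant.
\end{enumerate}
Then $L$ is semi-ample.
\end{thm}

\begin{cor}[Reid--Fukuda type]\label{rf}
For $(X,\Delta)$ as above, a nef Cartier divisor $L$ is semi-ample if
$aL-(K_X+\Delta)$ is nef and log big for some $a>0$.
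\end{cor}

\begin{cor}\label{ab}
If $(X,\Delta)$ as above is klt, $K_X+\Delta$ is nef and
$\kappa(K_X+\Delta)=\nu(K_X+\Delta)$, then $K_X+\Delta$ is semi-ample.
\end{cor}

Over $\mathbb C$, Corollary \ref{rf} goes back to Reid and Fukuda. Fujino
proved it for dlt pairs in \cite{F1}, and for lc pairs and quasi-log schemes
in \cite{F2} and \cite{F3}. Corollary \ref{ab} over $\mathbb C$ is due to
Kawamata \cite{Ka}. These proofs depend on vanishing theorems which fail in
characteristic $p$. There the base point free theorem is known for klt
threefolds with $p>5$ \cite{BW}, and for lc threefolds with $p>5$ when
$aL-(K_X+\Delta)$ is ample \cite{HNT}. For partial results in higher
dimension, see \cite{Ke}, \cite{CTX} and \cite{HaW}.

We use neither Kodaira type vanishing nor the log Minimal Model Program.
Instead we deform maps from normal surface germs to $X$. The dimension count
combines Mori's use of Frobenius \cite{Mo} with two ideas from the theory of
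arcs: finite dimensional formal models \cite{Dr}, and log discrepancies as
codimensions \cite{ELM}. It shows that the relation generated by
$L$-trivial curves (cf.\ \cite{B+}) has a generic finiteness property.
Sections are then glued and extended by Frobenius in the manner of Keel
\cite{Ke}.

\begin{rem}
(1) Over $\mathbb C$ one gets freeness of $|mL|$ for every $m\gg0$. In
characteristic $2$ and $3$ the relative form of that statement is false,
even for klt threefolds \cite[Theorem 1.2]{Ta}. We do not decide whether
$|p^eL|$ is free for $e\gg0$ in Corollary \ref{rf}, and we do not treat
non-projective $X$.

(2) Only one log resolution, that of $(X,\Delta)$, is used. It exists if the
pair is log smooth or if $\dim X\le3$ \cite{CP}.

(3) Strictness cannot be dropped. Over an uncountable field, blow up $12$
very general points of a nodal plane cubic. Let $\Delta$ be the strict
transform of the cubic, and let $L$ be the sum of $\Delta$ and the pull-back
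of a line. Then $K_X+\Delta\sim0$, $L$ is nef, and $\kappa=\nu$ on every
normalized stratum. But $L|_\Delta$ is non-torsion of degree zero. This is a
form of Zariski's example.
\end{rem}

\begin{notation}
(1) The ground field $k$ is algebraically closed of characteristic $p>0$.
Our terminology follows \cite{KM}. For a pair $(X,\Delta)$, the
$\bQ$-divisor $\Delta$ is effective.

(2) $A(w)$ is the log discrepancy of a divisorial valuation $w$. It is
homogeneous in $w$, and is zero for the trivial valuation.

(3) We often omit pull-backs. For an ideal $\fa$, we say that $P-\fa$ is nef
if this holds on a model where $\fa$ is the ideal of a divisor.

(4) $\Omega\supset k$ is an algebraically closed field of infinite
transcendence degree. We enlarge it when necessary.

(5) Fujita vanishing \cite{Ft} means the following. If $\mathcal G$ is a
coherent sheaf and $H$ is ample, there is $j_0$ such that
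$H^i(\mathcal G(jH+P))=0$ for $i>0$, $j\ge j_0$ and every nef Cartier
divisor $P$. For $j_0$ large these sheaves are also globally generated.
\end{notation}

\section{Preliminaries}

Here we fix the definitions and prove the auxiliary results.

\begin{defn}
An \emph{lc center} of an lc pair $(X,\Delta)$ is the center of a divisorial
valuation $w$ with $A(w)=0$. An \emph{lc stratum} is an lc center or $X$
itself. The numbers $\kappa$ and $\nu$ on a stratum are computed on its
normalization. A nef divisor is \emph{log big} if it is big on every stratum.
\end{defn}

\begin{lem}\label{izumi}
Let $(X,\Delta)$ be an lc pair with a log resolution, and let $\fa,\fa'$ be
nonzero ideals. There is a constant $c$ such that
$w(\fa)\le c\,(A(w)+w(\fa'))$ for every divisorial valuation $w$ with the
following property: each lc center which contains the center of $w$ and lies
in $V(\fa)$ also lies in $V(\fa')$.
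\end{lem}

\begin{proof}
On the resolution, let $\sum b_i\{z_i=0\}$ be the crepant boundary near the
center of $w$. Put $J=\{i\mid b_i=1,\ w(z_i)>w(\fa')\}$ and
$S=\{z_i=0,\ i\in J\}$. Then $S\not\subset V(\fa')$, so
$S\not\subset V(\fa)$. Only finitely many $S$ occur, so the orders of
$\fa|_S$ at points of $S$ are bounded by a constant $m>0$. By Fedder's
criterion $(\sum_J\{z_i=0\},\fa^{1/m})$ is $F$-pure, hence lc \cite{HW}. Thus
$w(\fa)/m\le A_0+\sum_{i\notin J}w(z_i)$, where $A_0\ge0$ is the log
discrepancy for $\sum\{z_i=0\}$. Now use
$A(w)=A_0+\sum(1-b_i)w(z_i)$.
\end{proof}

\begin{defn}
Let $L$ be a nef line bundle on a projective variety $T$. Let $\bL=\bL_T$ be
the total space of $L^{-1}$ minus the zero section, so that sections of $mL$
are functions on $\bL$. For $x,y\in T(\Omega)$ we write $x\sim y$ if they are
equal or lie on a connected curve of $L$-degree zero. For
$\ell,\ell'\in\bL(\Omega)$ we write $\ell\approx\ell'$ if they are equal or
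lie on a complete connected curve in $\bL_\Omega$.

Two scheme points of $T$ have the same \emph{type} if they carry equivalent
$\Omega$-points. The \emph{rank} of a type, and of its points, is the least
dimension of the closure of a point of that type. The rank of a subvariety is
that of its generic point.
\end{defn}

These notions do not change when $\Omega$ is enlarged. If $T'\to T$ is
surjective with connected fibers, then classes, types and ranks on $T'$ and
on $T$ correspond, and we identify them.

\begin{lem}\label{spec}
{\rm(1)} If $x\sim y$ specialize to $x_0,y_0$ along a valuation, then
$x_0\sim y_0$. If $\ell\approx\ell'$ and $\ell$ specializes to
$\ell_0\in\bL$, then $\ell'$ specializes to some $\ell'_0\in\bL$ with
$\ell_0\approx\ell'_0$.

{\rm(2)} If two morphisms $\varphi,\psi$ from a projective variety to $T$
have equivalent values at the generic point, then
$\varphi^*L\equiv\psi^*L$. Hence $\nu(L|_Z)$ depends only on the type of the
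generic point of $Z$.

{\rm(3)} The rank does not increase under specialization. If it stays the
same, so does the type.
\end{lem}

\begin{proof}
(1) The limit of a connected curve is connected and has the same $L$-degree.
For $\approx$, take the limit in the $\bP^1$-bundle
$\overline{\bL}\supset\bL$. Each of the two boundary sections has degree zero
on the limit and non-negative degree on its components. So it contains the
limit or is disjoint from it.

(2) By (1) we may assume that the source is a curve. After a finite cover we
reduce to two sections of a smooth fibered surface with $L$-trivial fibers.
By the Hodge index theorem $L$ is numerically a multiple of a fiber.

(3) Apply (1) to an equivalent point of least dimension.
\end{proof}

We write $\varphi\sim\psi$ for maps as in (2).

\begin{lem}\label{rigid}
Let $F$ be a smooth projective curve over $\Omega$, and let
$\varphi:F\to T$ be defined over an extension of $\Omega$. Assume that
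$\varphi(c_i)$ is equivalent to an $\Omega$-point for $b>2\deg\varphi^*L$
points $c_i\in F(\Omega)$. Then $\varphi\sim\varphi_0$ for a map $\varphi_0$
defined over $\Omega$.
\end{lem}

\begin{proof}
In the closure of $\varphi$ in the Hom scheme, join $\varphi$ to an
$\Omega$-point $\varphi_0$ by a curve $\Gamma$, over a larger field. Take
$\Gamma$ smooth and complete and resolve $F\times\Gamma\dashrightarrow T$.
Then $L$ pulls back to $L_0-\sum m_jE_j$, where $L_0$ comes from
$F\times\Gamma$, the $E_j$ are total transforms, and the $m_j\ge0$ are
integers. Let $d=\deg\varphi^*L$, and let $d'$ be the degree of $L_0$ on
$\{c\}\times\Gamma$. The strict transforms of $\{c_i\}\times\Gamma$ are
$L$-trivial by Lemma \ref{spec}, so $\sum m_j\ge bd'$. By the Hodge index
theorem, $0\le L_0^2-\sum m_j^2\le(2d-b)d'$. Hence $d'=0$.
\end{proof}

The proof of the next lemma uses the description of relative
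Riemann--Zariski spaces by semi-valuations (cf.\ \cite{Te}).

\begin{lem}\label{descent}
Let $\rho:T\to B_0$ be a morphism of normal projective varieties with
$\rho_*\cO_T=\cO_{B_0}$. Let $L\sim\rho^*H+G$ be nef, where $H$ and $G$ are
Cartier and $G=0$ over a non-empty open set $U$. Then there is a normal
projective modification $B\to B_0$, isomorphic over $U$, and a $\bQ$-Cartier
divisor on $B$ whose pull-back to a model of $T$ equals that of $G$.
\end{lem}

\begin{proof}
Call such modifications admissible. Let $\fj$ be the ideal of
$B_0\setminus U$, and let $w$ be a valuation of $k(T)/k$, of any rank,
centered on $B_0$ outside $U$. The prime ideal $\bigcap_i\fj^i\cO_w$ defines
a point $t$ of $T$ with values in a valued field. It lies over a point
$u\in U$, and $w(G)$ is the value of $G$ at $t$.

This value depends only on $u$ and on the induced valuation of $k(u)$.
Indeed, two such points $t,t'$ can be defined over one algebraically closed
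valued field, and then they lie in one connected fiber of $\rho$. Trivialize
$H$ near the center of $w$. The canonical section of $\cO(G)$ lifts that
fiber to $\bL$, and Lemma \ref{spec} (1) applies after scaling. Taking $t'$
algebraic over $k(u)$, we find $m>0$ and $g\in\cO_{U,u}^\times$ such that
$w'(mG-\dv g)=0$ for all $w'$ which give the same valued point $u$.

The valued point $u$ is determined by the centers of $w$ on the admissible
modifications, as one sees by blowing up the ideals $(g_1,g_2)+\fj^i$. The
set of $w'$ with $w'(mG-\dv g)\ne0$ is closed in the Riemann--Zariski space,
and compact in the constructible topology. So on some admissible $B$ its
image, which is closed, misses the center of $w$. Over a neighborhood of this
center we have $mG=\dv g$. By quasi-compactness one $B$ serves for all $w$.
The local equations glue because $B$ is normal.
\end{proof}

\begin{say}[Germs]\label{germs}
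A \emph{germ} is $\Sigma=\Spec R$, where $R$ is a complete normal local
$\Omega$-algebra of dimension two with residue field $\Omega$. Let
$\Sigma^\circ$ be the punctured spectrum and $\widetilde\Sigma$ a
sufficiently high log resolution. We write $\Theta(F)$ for the coefficient of
a curve $F$ in a divisor $\Theta$, and $D^*$ for the numerical pull-back of a
divisor $D$ on $\Sigma$. A divisor $\Theta$ is \emph{anti-nef} if
$\Theta\cdot F\le0$ for all exceptional $F$. Negative definiteness gives a
minimum principle:
\begin{enumerate}
\item[(M)] Every connected component of the negative part of a divisor
$\Theta$ contains a non-exceptional curve or a curve $F$ with
$\Theta\cdot F>0$.
\end{enumerate}

A \emph{parameter} is a non-unit $s\in R$ such that $C=\{s=0\}$ is a reduced
curve. The strict transforms $C_j$ of its branches are the \emph{ends}. For
$D$ without common component with $C$, the number
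$(D\cdot C)=\sum_jD^*\cdot C_j$ is the degree of $D$ over $\Omega((s))$.
General sections of very ample exceptional divisors on $\widetilde\Sigma$
give \emph{general} parameters. Their ends meet the exceptional locus
transversally at general points, and every exceptional curve carries an end.
We can prescribe approximately the proportions of ends on the various
exceptional curves $F$, and can make all $\ord_Fs$ prime to $p$.

Let $f:\Sigma^\circ\to Y$ be a morphism to a projective variety. It extends
to $\widetilde\Sigma$. For an ideal $\fa$ on $Y$, let $G(\fa)$ be the divisor
of its pull-back. For a $\bQ$-Cartier divisor $P$, let $\Pi(P)$ be the
exceptional divisor with $\Pi(P)\cdot F=-f^*P\cdot F$ for all exceptional
$F$. It is effective and anti-nef if $P$ is nef. Put
$$e_f(P)=\sum_j\Pi(P)\cdot C_j=\sum_F\ord_F(s)\,(f^*P\cdot F),$$
and let $w_j$ be the order of vanishing along the arc $C_j\to Y$. Since
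$f^*P+\Pi(P)$ is a numerical pull-back,
\begin{equation}\label{degree}
(f^*P\cdot C)=\sum_jw_j(P)+e_f(P).
\end{equation}
Let $E$ be a prime divisor which is Cartier along $f(\Sigma^\circ)$, and put
$v=\ord_E$ and $D=f^*E$ on $\Sigma$. If $P-\fa$ is nef, then
$G(\fa)+\Pi(P)$ is anti-nef, and (M) gives
\begin{equation}\label{super}
G(\fa)+\Pi(P)\ge v(\fa)D^*.
\end{equation}
\end{say}

\begin{lem}\label{exist}
Let $Y\to X$ be a birational morphism of normal projective varieties. Let
$Y^\circ\subset Y$ be a smooth open set such that $Y^\circ\to X$ is an
isomorphism over the complement of a closed set $X_1$ of codimension $\ge2$.
Let $P\to X_\Omega$ be smooth and projective, with $P$ irreducible of
dimension $l\ge3$. Let $\Gamma\subset P$ be a connected curve, and let $y_i$
be finitely many closed points of $Y^\circ\times_XP$ over $\Gamma$.

Then there are a germ and a morphism $\widetilde\Sigma\to Y\times_XP$ such
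that $\Sigma^\circ$ maps into $Y^\circ$, the exceptional locus maps onto
$\Gamma$, and each $y_i$ is the image of a non-exceptional curve. We can
require that the image in $Y$ is not contained in a given proper closed set.
\end{lem}

\begin{proof}
Choose an ideal with zero set $\Gamma$ whose normalized blow-up $P_1$
extracts the valuations $\ord_{y_i}$. Let $G$ be the exceptional Cartier
divisor, with components $G_j$. It is connected. It is even connected in
codimension one, by Grothendieck's theorem on Cartier divisors in normal
varieties \cite[XIII, 2.1]{SGA}. Let $H$ be ample on $P$. For $d\gg0$ we have
$-G\cdot G_j\cdot(dH-G)^{l-2}>0$, because $-G$ is relatively ample and
$H^2\cdot G_j\equiv0$.

Let $S$ be a general complete intersection of $l-2$ members of a multiple of
$dH-G$. It is a normal surface. The curve $S\cap G$ is connected, and $G$ is
negative on its components $S\cap G_j$. Moreover $S\cap G$ misses the strict
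transform of the preimage of $X_1$. So the preimage of $S\cap G$ on a
resolution of $S$ is connected and negative definite.

The curve cut on $S$ by the divisor of $\ord_{y_i}$ maps to $y_i$. Blow up a
general point of it, for each $i$. Now contract the strict transform of the
preimage of $S\cap G$, but not the new curves, by Artin's theorem
\cite[6.12]{Ar}. The completion at the resulting point is the required germ.
\end{proof}

\section{Deformation of germs}

In this section $Y$ is a normal projective variety of dimension $n$, and
$\Delta_Y$ is a $\bQ$-divisor, not necessarily effective, with
$K_Y+\Delta_Y$ $\bQ$-Cartier. We fix a smooth open set $Y^\circ$ and a prime
divisor $E$ which is smooth on $Y^\circ$, and put $v=\ord_E$. We assume that
$\Delta_Y\ge(1-A(v))E$ on $Y^\circ$. We allow $E=0$. Finally, $L$ is a nef
Cartier divisor, and $H_Y$ is a divisor such that $H_Y+mL$ is very ample for
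all $m\ge0$.

\begin{prop}\label{key}
Let $\Sigma$ be a germ with a parameter $s$. Let $f:\Sigma^\circ\to Y^\circ$
be a morphism which maps no end into $E\cup\Supp\Delta_Y$, and put $D=f^*E$.
Let $Q$ be a reduced divisor on $\Sigma$ containing no end, and let $\delta$
be the delta invariant of $C$. Then there are an extension $\Omega'$ of
$\Omega$, a finite extension $\Omega'[[s']]$ of $\Omega'[[s]]$ with
normalized base change $\pi:\Sigma'\to\Sigma$, and a morphism
$f':\Sigma'^\circ\to Y^\circ$ with the following properties.
\begin{enumerate}
\item The ends $C'_j$ dominate $Y$, their valuations $w_j$ are divisorial or
trivial, and
$$\sum_jA(w_j)-e_{f'}(K_Y+\Delta_Y)\le
A(v)(D\cdot C)+(n+2)\bigl((Q\cdot C)+2\delta\bigr).$$
\item $f'^*E=\pi^*D$, and $f'=f\pi$ over $Q$. There is an isomorphism
$f'^*L\simeq\pi^*f^*L$ on $\Sigma'^\circ$ which is the identity over $Q$.
\item $e_{f'}(L)\le e_f(L)$.
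\item Assume that $e_f(L)=0$ and that $\fa\otimes\cO(H_Y+mL)$ is globally
generated for all $m\ge0$. Then the intersection number of
$G(\fa)+\Pi(H_Y)$ with each end is not larger for $f'$ than for $f$.
\item Let $\cF$ be the set of exceptional curves with $L\cdot F>0$. Assume
for each $F\in\cF$ that $\ord_Fs=1$, and that $Q$ contains more than
$2L\cdot F$ sections over $\Omega[[s]]$ through distinct points of $F$. Then
$f'|_F\sim f|_F$ for $F\in\cF$, and $f'^*L$ has degree zero on all other
exceptional curves.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: coordinates.} Take $m>e_f(H_Y)$, and put $H_1=H_Y+mL$ and
$H_2=H_1+L$. Embed $Y$ in a product of two projective spaces by $H_1$ and
$H_2$. A \emph{form} is a bihomogeneous polynomial in the coordinates. Let
$\bT\to Y$ be the corresponding $\mathbb G_m^2$-torsor. Choose general
coordinates $x_0,\dots,x_n\in H^0(H_1)$ and $x_{n+1}\in H^0(H_2)$. The
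Jacobian of $x:\bT\to\mathbb A^{n+2}$ is a section $\varrho$ of
$K_Y+(n+1)H_1+H_2$, and it vanishes identically on no end. Put
$\Xi=\dv\varrho+\Delta_Y$.

Choose $t$ such that $R$ is finite over $\Omega[[s,t]]$. The modules
$M=H^0(\Sigma^\circ,f^*(aH_1+bH_2))$ are reflexive, hence free over
$\Omega[[s,t]]$. Let $M_1,M_2$ be those of $H_1,H_2$. For an
$\Omega[[s]]$-algebra $\Lambda$, the subscript $\Lambda$ means
$\otimes_{\Omega[[s,t]]}\Lambda[[t]]$. The map $f$ is given by a tuple $u^0$
of elements of $M_1$ and $M_2$, one for each coordinate. For such a tuple $u$
and a form $g$ we write $u(g)$ for the value of $g$ at $u$.

Let $\Omega[[t_j]]$ be the ring of $C_j$. Let $\ord_j\mu$ be the order of
$\mu\in M$ in $M\otimes\Omega[[t_j]]$ modulo torsion. The module $M/sM$ has
colength at most $\delta$ in the sum of these rank one modules, since a
general element generates each of them. The number
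$\kappa_{ij}=(\dv\mu)^*\cdot C_j-\ord_j\mu$ does not depend on $\mu\in M_i$,
and is unchanged by the base changes in the statement. Computing the length
of $M_i/(s,\mu)$ on the normalization of $C$ gives
$\sum_j\kappa_{ij}\le\delta$. For the map defined by a tuple $u$, and for
$g\in H^0(H_i)$, we therefore have
\begin{equation}\label{orders}
\ord_ju(g)+\kappa_{ij}=w_j(\dv g)+\Pi(H_i)\cdot C_j .
\end{equation}

\emph{Step 2: admissible tuples.} Let $O=\Omega'[[s']]$ be as in the
statement, and put $K=O[1/s']$ and $R_K=R_O[1/s']$. The ring $R_O$ is a
domain: it is reduced, a separable base change is normal because $C$ is
reduced, and a purely inseparable one is a homeomorphism. Its normalization
is a germ with parameter $s'$ and with the same ends. Call a tuple $u$ over
$O$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(a)] $u(g)=0$ if $g$ vanishes on $Y$, $u(g)\in M(-D)_O$ if $g$ vanishes
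on $E$, and $u\equiv u^0$ modulo $M(-Q)_O$.
\item[(b)] $u$ defines a morphism $\Spec R_K\to Y^\circ$ which pulls $E$ back
to $D$.
\item[(c)] $\ord_ju(g)\le\ord_ju^0(g)$ for all $j$ and all forms $g$.
\item[(d)] Under the assumptions of (5), the map $f_u$ defined by $u$
satisfies $f_u|_F\sim f|_F$ for $F\in\cF$.
\end{enumerate}
By (a)--(c), $f_u$ maps the punctured germ to $Y^\circ$ and satisfies (2). By
(c) and \eqref{orders} it satisfies (4), and $e_{f_u}(H_1)\le e_f(H_1)$. This
gives (3), by the choice of $m$. Then (d) gives (5), by Lemma \ref{spec} (2).

The numbers $\xi(u)=(f_u^*\Xi\cdot C)$ have bounded denominators and are at
least $(1-A(v))(D\cdot C)$. Fix an admissible $(O,u)$ with $\xi(u)$ minimal.
Put
$$c=\xi(u)+A(v)(D\cdot C)+(n+2)(Q\cdot C).$$

\emph{Step 3: a large family.} Put $\cM=(M_1^{n+1}\oplus M_2)_O$ and fix a
basis over $O[[t]]$. Take an integer $l>c+(n+2)\delta$. Let
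$\cM^{<l}\subset\cM$ consist of the elements of degree $<l$ in $t$, and let
$d$ be its rank over $O$. On Artinian local $O$-algebras, consider the
deformations of $u$ which satisfy (a) and whose $x$-coordinates differ from
those of $u$ by an element of degree $<l$. This functor commutes with fiber
products. A first order deformation is determined by its $x$-coordinates,
since $x$ is generically \'etale along $C$ and $M_i/sM_i$ is torsion-free. So
the functor is pro-represented by a quotient $\Lambda$ of
$O[[a_1,\dots,a_d]]$, where the $a_i$ are coordinates on $\cM^{<l}$. Let
$\fp$ be the kernel of the map $\Lambda\to O$ given by $u$. We claim that
$\dim\Lambda_\fp\ge d-c$.

The completion of $\Lambda_\fp$ represents the same problem on Artinian local
$K$-algebras with residue field $K$, because a solution over such an algebra
is defined over a finite local $O$-subalgebra. First omit the degree
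condition and the condition along $Q$. Then we are deforming a section of a
smooth scheme over the affine scheme $\Spec R_K$, namely a twist of
$\bT|_{Y^\circ}$, subject to $D$ mapping into the smooth divisor $E$. This
problem is unobstructed. Its tangent module $\mathcal T$ has colength
$(D\cdot C)$ in the pull-back of the tangent bundle of $\bT$. Hence
$dx:\mathcal T\to\cM[1/s']$ is injective, with cokernel of dimension
$$(f_u^*(\Xi-\Delta_Y)\cdot C)+(D\cdot C)\le\xi(u)+A(v)(D\cdot C).$$
The tangent space and an obstruction space for the full problem are the
kernel and the cokernel of
$$\mathcal T\longrightarrow(\cM/\cM^{<l})[1/s']\oplus K^{(n+2)(Q\cdot C)}.$$
The index of this map is at least $d-c$, which proves the claim.

We replace $\Lambda$ by its quotient by a suitable minimal prime contained in
$\fp$. Then $\Lambda$ is a domain, $s'\ne0$, and every component of
$\Spec\Lambda/s'$ has dimension at least $d-c$.

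\emph{Step 4: generic members are admissible.} Take a discrete valuation of
the fraction field of $\Lambda$ centered on $\Spec\Lambda/s'$. Complete its
ring and extend the residue field to an algebraic closure. The universal
tuple gives a tuple $u'$ over the resulting ring. It satisfies (a), and it
satisfies (c) by semicontinuity.

Condition (b) fails on a closed subset of $\Spec R_\Lambda[1/s']$. This
subset lies in the zero locus of $g$, where $g$ is a form of positive
bidegree vanishing on $E\cup(Y\setminus Y^\circ)$ but on no end. That zero
locus is finite over $\Lambda$ by Weierstrass preparation. So the image of
the subset in $\Spec\Lambda[1/s']$ is closed. It omits $\fp$, hence the
generic point. This proves (b).

For (d), let $F\in\cF$. The local ring $\cO$ of
$\widetilde\Sigma\times_RR_\Lambda$ at the generic point of $F_{\Omega'}$ is
flat over $\Lambda$, with closed fiber the field $\Omega'(F)$. Up to a common
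power of $s$, the $H_1$-coordinates of the universal tuple form a vector over
$\cO$. Let $J_F\subset\Lambda$ be the smallest ideal such that $J_F\cO$
contains its entries. It exists because
$\widehat{\cO}\simeq\Omega'(F)\widehat\otimes\Lambda$. Write the vector as
$\sum\lambda_ig_i$, with $\lambda_i$ minimal generators of $J_F$. Then the
residues of the vectors $g_i$ are linearly independent over $\Omega'$.

Blow up $\prod_FJ_F$, and let $T$ be the locus $s'=0$ in the blow-up. It is
connected, since the blow-up is integral and proper over the complete local
ring $\Lambda$. Dividing by a local generator of $J_F$, we obtain a family of
rational maps $\varphi_{F,\tau}$ from $F$ to $Y$, for $\tau\in T$. If $u'$
comes from a valuation centered at $\tau$, then
$f_{u'}|_F=\varphi_{F,\tau}$. Let $T_1$ be the set of $\tau$ such that
$\varphi_{F,\tau}\sim f|_F$ for all $F\in\cF$. It contains the point given by
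$u$, and it is stable under specialization by Lemma \ref{spec}.

Let $\tau$ specialize to $\tau_1\in T_1$, and take $u'$ centered at $\tau$.
As $L$ is nef,
$\deg\varphi_{F,\tau}^*L\ge\deg\varphi_{F,\tau_1}^*L=L\cdot F$. By (3) for
$u'$, equality holds and all other exceptional curves are $L$-trivial. So
$\varphi_{F,\tau}(c_i)\sim f(c_i)$ at the points $c_i$ where the sections in
$Q$ meet $F$. By Lemma \ref{rigid}, $\varphi_{F,\tau}$ is equivalent to a map
defined over $\Omega'$. Specializing, we get
$\varphi_{F,\tau}\sim\varphi_{F,\tau_1}$. Thus $T_1$ is also stable under
generization, and $T_1=T$. This proves (d).

\emph{Step 5: the inequality.} Let $\overline\Lambda$ be the reduced ring of
a component of $\Spec\Lambda/s'$, with fraction field $\Bbbk$. Take $u'$ from
a height one prime of the normalization of $\Lambda$ over this component, and
put $f'=f_{u'}$. Its ends are obtained by field extension from arcs
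$\gamma_j:\Spec\Bbbk((t_j))\to\bT$. It remains to prove (1).

The continuous $\Omega'$-derivations $\partial:\overline\Lambda\to\Bbbk$ form
a space of dimension at least $\dim\overline\Lambda\ge d-c$. Let them act on
the coefficients of the $\gamma_j$. A derivation is determined by the
$\partial a_i$. So the vectors $\partial x$ form a subspace of codimension at
most $c$ in $\cM^{<l}\otimes\Bbbk$.

Put $\widetilde\cM=\bigoplus_j\Bbbk[[t_j]]^{n+2}$. It contains
$(\cM/s')\widehat\otimes\Bbbk$ with colength at most $(n+2)\delta$. Let
$\cM'$ be the $\prod_j\Bbbk[[t_j]]$-submodule spanned by the $\partial x$.
Then $\cM'+t^l\widetilde\cM$ has colength at most $c+(n+2)\delta<l$. By
Nakayama's lemma $\cM'\supset t^{l-1}\widetilde\cM$. So for each $j$ there
are $n+2$ derivations such that the numbers
$c_j=\ord_{t_j}\det(\partial_i\gamma_j^*x_\alpha)$ satisfy
\begin{equation}\label{colength}
\sum_jc_j\le c+(n+2)\delta .
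\end{equation}
In particular the $\gamma_j^*x_\alpha$ are algebraically independent over
$k$. Hence $\gamma_j$ is dominant and $w_j$ is a valuation of $k(Y)$.

For $i=1,2$, let $y_i\in H^0(H_i)$ be nonzero at the center of $w_j$. We
view it as a function on $\bT$, and put $b_{ij}=\ord_ju'(y_i)$. Then
$$dx_0\wedge\dots\wedge dx_{n+1}=y_1^{n+1}y_2\;\omega\wedge d\log y_1\wedge
d\log y_2,$$
where $\omega$ is a rational $n$-form on $Y$ with divisor $\dv\varrho$ near
that center. For a separating transcendence basis $z$ of $k(Y)$, write
$\omega=g_z\,d\log z_1\wedge\dots\wedge d\log z_n$. We have
$\partial g/g\in\Bbbk[[t_j]]$ for every nonzero $g\in\Bbbk((t_j))$. Therefore
\begin{equation}\label{logform}
c_j\ge(n+1)b_{1j}+b_{2j}+w_j(g_z).
\end{equation}

Suppose that $w_j$ is non-trivial. By \eqref{logform}, the
$\cO_{w_j}$-module spanned by all $d\log g$, $g\in k(Y)^\times$, is bounded,
hence free of rank $n$. Its reduction is spanned by the logarithmic
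differential of a uniformizer and by the differentials of the residue field.
As $k$ is perfect, the residue field has transcendence degree $n-1$. So $w_j$
is divisorial \cite[2.45]{KM}. Let $z$ consist of a uniformizer and of units
with separating residues. Then $w_j(g_z)=A(w_j)+w_j(\Xi)$. This formula also
holds when $w_j$ is trivial.

By \eqref{orders}, $\sum_jb_{ij}\ge e_{f'}(H_i)-\delta$. By \eqref{degree},
$$\sum_jw_j(\Xi)=\xi(u')-e_{f'}\bigl(K_Y+\Delta_Y+(n+1)H_1+H_2\bigr).$$
Summing \eqref{logform} and using \eqref{colength}, we get
$$\sum_jA(w_j)-e_{f'}(K_Y+\Delta_Y)+\xi(u')\le c+2(n+2)\delta .$$
Since $u'$ is admissible, $\xi(u')\ge\xi(u)$. This proves (1).
\end{proof}

\begin{defn}
Let $q$ be a power of $p$. A \emph{move} of exponent $q$ replaces $(R,s)$ by
$(R^{1/q},s^{1/q})$ and then applies Proposition \ref{key}. We again write
$\pi:\Sigma'\to\Sigma$ for the composite.
\end{defn}

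The first operation multiplies $(D\cdot C)$ by $q$. It changes neither
$\delta$ nor $(Q\cdot C)$, if $Q$ is replaced by its reduced preimage. So for
$e_f(L)=0$, $N=L-(K_Y+\Delta_Y)$ and $q\to\infty$ we get
\begin{equation}\label{move}
\sum_jA(w_j)+e_{f'}(N)\le qA(v)(D\cdot C)+O(1).
\end{equation}

\begin{lem}\label{sheet}
Consider a move for a general parameter, and an end $C_j$ on an exceptional
curve $F$. Then exactly one curve $F'$ of $\widetilde\Sigma'$ dominates $F$.
Let $D\neq0$, and write $h$ for $D^*$ and its pull-back. If $\Theta$ is
effective and anti-nef on $\widetilde\Sigma'$ and does not contain $C_j'$,
then
$$\frac{\Theta(F')}{h(F')}\le\frac{\Theta\cdot C'_j}{h\cdot C'_j}.$$
If $\Theta=G(\fa)+\Pi(H_Y)$ is as in Proposition \ref{key} {\rm(4)}, the
right hand side is at most the value of $\Theta(F)/h(F)$ for $f$.
\end{lem}

\begin{proof}
Frobenius is a homeomorphism. So for the first claim it is enough to see that
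$\Omega'((s))$ is algebraically closed in the completion $\Omega'(F)((z))$ of
the function field along $F$. Here $z$ is a local equation of $F$ at
$F\cap C_j$. A subextension of degree $e$ would make the leading coefficient
of $s$ an $e$-th power. That coefficient has a simple zero at $F\cap C_j$, so
$e=1$.

Let $e'=\ord_{s'}s$. Over $\Omega'$ we have $\deg\pi=qe'$ and
$h\cdot C'_j=q\,h(F)$. The divisor $\pi^*C_j-e'C'_j$ is effective and
exceptional. Hence
$$qe'\,h(F)\,\Theta(F')/h(F')=(\pi_*\Theta)(F)\le\Theta\cdot\pi^*C_j\le
e'\,\Theta\cdot C'_j .$$
The last claim follows from Proposition \ref{key} (4).
\end{proof}

\section{Generic finiteness}

\begin{say}[Setting]\label{setting}
Let $(X,\Delta)$ be a projective lc pair. Let $\widetilde X\to X$ be
birational and let $\widetilde X\to B$ be surjective with connected fibers,
where $\widetilde X$ and $B$ are normal and projective. We are given nef line
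bundles on $X$ and on $B$ with the same pull-back, both denoted by $L$. Let
$H$ be very ample on $B$, let $\fe$ be a nonzero ideal on $X$, and let
$c_0>0$ and $r_0\ge0$ be integers. We assume that
$$N=L-(K_X+\Delta)\quad\text{and}\quad c_0N-H-\fe\quad\text{are nef.}$$
If $\fe\ne\cO_X$, we assume in addition that $(X,\Delta)$ has a log
resolution, that $L$ is strictly log abundant, and that every lc center in
$V(\fe)$ has rank at most $r_0$.
\end{say}

\begin{defn}
A reduced closed subscheme $W\subset B$ is \emph{$L$-closed} if for every
$\varepsilon>0$ there are positive integers $\alpha,\beta,\gamma$ with
$\alpha\le\varepsilon\gamma$, and an ideal $\fb\subset I_W^\gamma$ with zero
set $W$, such that $\fb\otimes\cO(\alpha H+\beta L)$ is globally generated.
\end{defn}

Thus $B$ is $L$-closed. An $L$-trivial curve $\Gamma$ which meets an
$L$-closed set lies in it, since otherwise $\alpha H\cdot\Gamma\ge\gamma$.

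Let $W\ne\emptyset$ be $L$-closed, and let $\fD$ be a type of maximal rank
$r$ in $W$. By Lemma \ref{spec} (3), $\fD$ is stable under generization in
$W$. Choose a subvariety $V\subset W$ of dimension $r$ whose generic point is
in $\fD$. No other point of $V$ is in $\fD$. In particular no complete curve
of $V_\Omega$ lies entirely over $\fD$, because it meets an ample divisor of
$V$. For $\ell\in\bL(\Omega)$ over $\fD$ put
$$S(\ell)=\{\ell'\in\bL_V(\Omega)\mid\ell'\approx\ell\}.$$

\begin{prop}\label{generic}
Assume that $r\ge r_0$. Then:
\begin{enumerate}
\item $L$ is torsion on the normalization of every $L$-trivial curve over
$\fD$;
\item $S(\ell)$ is finite and non-empty;
\item $L|_V$ is big.
\end{enumerate}
\end{prop}

\begin{proof}
We apply Section 2 to normal projective models $Y$ over $\widetilde X$, with
crepant boundary $\Delta_Y$. We obtain $Y^\circ$ by deleting the singular
loci of $Y$ and $E$, and all divisors other than $E$ which are exceptional
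over $X$. Germs come from Lemma \ref{exist}, and their images are not
contained in any of the divisors or zero sets in question.

A \emph{test germ} is a map $f:\Sigma^\circ\to Y^\circ$ whose exceptional
curves are $L$-trivial and lie over $\fD$. A move with $Q\ne0$ takes test
germs to test germs, so its valuations $w_j$ are centered in $\fD$. When
$D\ne0$ we take $Q=D_{\rm red}$ and put $h=D^*$.

We use the following remark. Let $Z$ be a reduced closed subscheme of $X$ or
of $B$, with ideal $I$. Choose an ideal $\fc\supset I$, vanishing on no
component of $Z$, such that the strict transform of $Z$ in the blow-up of
$\fc$ is the normalization $Z'$. This strict transform is defined by
$\bigoplus_i(I\cap\fc^i)$, which is generated in degrees at most some
$k_0\ge1$. So a valuation $w$ with $w(I)>k_0w(\fc)$ is centered on $Z'$. Let
$Y$ dominate the blow-up. We call an exceptional curve \emph{good} if its
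coefficient in $G(I)-k_0G(\fc)$ is positive. Good curves map to $Z'$.

We say that we are in \emph{Case} I if no lc center in $V(\fe)$ meets $\fD$,
and in \emph{Case} II otherwise. For $W\ne B$, Steps 1 and 2 produce $Z$ and
$E$, with generic points over $\fD$, such that $E$ maps to $Z'$ and the
following holds.
\begin{enumerate}
\item[$(*)$] Let $f$ be a test germ with $D=D_1+D_2$, where $D_1,D_2>0$ have
no common component. After finitely many moves, the preimages of $D_1$ and
$D_2$ are joined by a chain of good curves.
\end{enumerate}
We put $h_i=D_i^*$.

\emph{Step 1: $(*)$ in Case} I. By Lemma \ref{izumi} there is
$0<\eta\le1/c_0$ such that $A'(w)=A(w)-\eta w(\fe)\ge0$ for all divisorial
$w$ centered in $\fD$. In this step $w$ ranges over these valuations. By
\eqref{move} and \eqref{super}, a move of a test germ satisfies
\begin{equation}\label{one}
\sum_jA'(w_j)+\eta\,e_{f'}(H)\le qA'(v)(D\cdot C)+O(1).
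\end{equation}

Now let $W\ne B$. For $\fb$ as in the definition of $L$-closed sets, put
$\lambda=\inf_wA'(w)/w(\fb)$. Testing on one fixed $w$ shows that
$\lambda\gamma$ is bounded independently of $\fb$. So we can choose $\fb$
with $\lambda\alpha\le\eta/2$. Put $A''(w)=A'(w)-\lambda w(\fb)\ge0$. By
\eqref{super} and \eqref{one},
\begin{equation}\label{two}
\sum_jA''(w_j)+\frac\eta2\,e_{f'}(H)\le qA''(v)(D\cdot C)+O(1).
\end{equation}
Call a closed set $Z\subset W$ critical if $\inf A''(w)/w(I_Z)=0$, where $w$
is centered on $Z$. The set $W$ is critical. Take a minimal critical set $Z$.
It is irreducible and meets $\fD$, so its generic point is in $\fD$. By
minimality, $w(\fc)$ is bounded by a constant times $A''(w)$.

Choose $c_1$ such that $c_1H-I$ and $c_1H-\fc$ are nef, and put
$\Theta=G(\fc)+c_1\Pi(H)$. By \eqref{two} there is a constant $c_2$,
independent of $v$ and of the germ, such that after a move
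$$\sum_j\Theta\cdot C'_j\le c_2\,qA''(v)(D\cdot C)+O(1).$$
Since $Z$ is critical, we can choose $v=\ord_E$ with $v(I)>k_0v(\fc)$ and
$$2c_2A''(v)<\tau:=v(I)/(2k_0+2).$$

Let $f$ be as in $(*)$. The coefficients of $h_1-h_2$ change sign along a
chain from $D_1$ to $D_2$. After blowing up nodes, we find an exceptional
curve $F$ with $h_1(F)=h_2(F)$. Choose a general parameter whose ends on $F$
contribute at least half of $(D\cdot C)=\sum_jh\cdot C_j$. For $q\gg0$, one
of these ends satisfies $\Theta\cdot C'_j<\tau\,h\cdot C'_j$. By Lemma
\ref{sheet}, $\Theta(F')<2\tau h_i(F')$ for $i=1,2$.

By (M), applied to $\Theta-2\tau h_i$, the curve $F'$ is joined to the
preimage of $D_i$ by exceptional curves on which $\Theta<2\tau h$. On these
curves \eqref{super} gives
$$G(I)\ge v(I)h-\Theta>2k_0\tau h>k_0G(\fc).$$
So they are good.

\emph{Step 2: $(*)$ in Case} II. An lc center in $V(\fe)$ which meets $\fD$
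has rank at most $r_0\le r$. So its generic point is in $\fD$, by Lemma
\ref{spec} (3). Let $Z\subset X$ be the union of all lc centers with generic
point in $\fD$. They all have the same $\nu$, by Lemma \ref{spec} (2). By
strictness, none of them contains another, and $W\ne B$. It follows that no
lc center in $V(\fc)$ meets $\fD$. Choose $v=\ord_E$, centered in $\fD$, with
$A(v)=0$ and $v(\fe)>0$. Then $v(I)>0=v(\fc)$. We delete $E\cap V(\fc)$ from
$Y^\circ$.

Take $H_Y$ so ample that Proposition \ref{key} (4) applies to $I$ and $\fc$.
Put
$$\Psi=G(I)+k_0\Pi(H_Y),\qquad\Theta=k_0G(\fc)+k_0\Pi(H_Y).$$
Both are effective and anti-nef, and $\Psi\ge v(I)h$. A curve is good exactly
when $\Psi>\Theta$ on it.

After a move we have $\sum_jA(w_j)+e_{f'}(N)=O(1)$. By Lemma \ref{izumi},
$w_j(\fc)=O(1)$, and $w_j(\fe)$ is at most a constant times $w_j(I)+O(1)$. On
the other hand $w_j(\fe)\ge v(\fe)\,h\cdot C'_j-O(1)$ by \eqref{super}. So
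there is $c>0$, independent of the germ, such that for $q\gg0$ and all $j$
\begin{equation}\label{ends}
(\Psi-\Theta)\cdot C'_j\ge2c\,h\cdot C'_j .
\end{equation}

Fix a test germ with $D\ne0$ and a resolution $\widetilde\Sigma$. Make an
infinite sequence of moves, each with a general parameter and with $q$ so
large that \eqref{ends} holds. By Lemma \ref{sheet}, each exceptional curve
$F$ of $\widetilde\Sigma$ has a unique lift at every stage, which we also
call $F$, and $\theta(F)=\Theta(F)/h(F)\ge0$ never increases. So at some move
all the $\theta(F)$ drop by less than $c$. We stop just before that move.
Applying Lemma \ref{sheet} and \eqref{ends} to it, we get
\begin{equation}\label{net}
\Psi(F)/h(F)\ge\theta(F)+c\quad\text{for all exceptional }
F\subset\widetilde\Sigma .
\end{equation}

To deduce $(*)$, we choose $\widetilde\Sigma$ suitably. Start from a log
resolution of all the data for the initial $f$, and let $\theta_0$ be the
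largest $\theta(F)$. Blow up the points of $D$ on the exceptional locus until
every curve $F$ meeting $D_i$ has $\theta(F)<v(I)/2$ and $h_i(F)>h(F)/2$. Fix
$\varepsilon>0$ with $(1-\varepsilon)(\theta_0+c)>(1+\varepsilon)\theta_0$.

Let $F^\vee$ be the exceptional divisor which has degree $-1$ on $F$ and
degree $0$ on the other exceptional curves. Blow up nodes until, for any two
adjacent exceptional curves $F$ and $F_1$, the values of $F^\vee/h$, $h_1/h$
and $h_2/h$ at $F_1$ are within factors $1\pm\varepsilon$ of their values at
$F$. This is possible by uniform continuity on the compact dual graph.
Indeed, if $F$ is the monomial divisor with weights $(a_1,a_2)$ at a node
$F_1\cap F_2=\{z_1=z_2=0\}$, then the value of $F^\vee$ at a point $w$ of the
graph is $a_1w(F_1^\vee)+a_2w(F_2^\vee)$, plus
$\min(a_2w(z_1),a_1w(z_2))$ if $w$ is on that edge. These blow-ups preserve
$\theta\le\theta_0$.

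Now make moves until \eqref{net} holds. We show that every exceptional curve
$F$ of $\widetilde\Sigma$ is joined to $D_i$ by good curves. By (M), there is
a chain of exceptional curves from $F$ to $D_i$ along which $\Theta/h_i$ is
at most its value at $F$. Take a shortest one. Consider its part between $F$
and the next curve of $\widetilde\Sigma$, or between $F$ and $D_i$ if there
is no such curve. Since lifts are unique, this part lies over a node of the
exceptional locus or over a point of $F\cap D_i$.

In the first case $\Theta/h\le(1+\varepsilon)\theta(F)$ on this part. By (M)
we have $\Psi\ge(\Psi(F)/F^\vee(F))F^\vee$, so
$\Psi/h\ge(1-\varepsilon)(\theta(F)+c)$ on it. In the second case
$\Theta/h\le2\theta(F)<v(I)\le\Psi/h$. So this part is good. We conclude by
induction, first on $\Theta(F)/h_i(F)$ and then on the length of the chain.

\emph{Step 3: proof of} (1). It suffices to treat an $L$-trivial curve
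$\Gamma\subset X_\Omega$ over $\fD$. We use Lemma \ref{exist} with
$P=X_\Omega\times\bP^2$. For moves of test germs, the isomorphism
$f'^*L\simeq\pi^*f^*L$ extends to $\widetilde\Sigma'$, because its divisor is
exceptional and numerically trivial.

In Case II, enlarge $\Gamma$ to a connected $L$-trivial curve through the
image of a generic $\Omega$-point of $E$. We get a test germ with $D\ne0$ and
with an exceptional curve $F$ dominating $\Gamma$. By \eqref{net}, after some
moves a cover of $F$ maps to a component $Z_1$ of $Z'$, with the same
pull-back of $L$.

As $L|_{Z_1}$ is abundant, the fixed part of a suitable $|mL|_{Z_1}|$ is
vertical for the map given by the moving part $M$. Indeed
$M^\nu\cdot L\equiv0$, where $\nu=\nu(L|_{Z_1})$. So by Lemma \ref{descent},
on a model of $Z_1$ a multiple of $L$ is the pull-back of a nef and big
divisor under a fibration onto a variety $B_1$. Here
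$\dim B_1=\nu=\nu(L|_V)\le r$. By the definition of rank, $\dim B_1=r$, and
points over $\fD$ map to the generic point of $B_1$. No $L$-trivial curve of
$B_{1,\Omega}$ passes through a generic point. So $L$ is torsion on the cover
of $F$, which proves (1). We have also shown $\nu(L|_V)=r$, which is (3) in
Case II.

In Case I, take $E=0$, a test germ with $F$ dominating $\Gamma$, and any
$Q\ne0$. By \eqref{one}, $e_{f'}(H)$ is bounded as $q\to\infty$. So the
exceptional loci map to connected $L$-trivial curves of bounded degree in $B$
through a fixed point. These lie in a fixed closed set $T\subset B_\Omega$,
and $L|_T\equiv0$ by Lemma \ref{spec} (2). Stratify $T$ by normal
subvarieties. We find a normal projective variety $T_1$, finite over $T$,
such that $f'|_{F'}$ gives maps $\varphi:F'\to T_1$ of bounded degree for
infinitely many $q$. They satisfy $\varphi^*L\simeq\pi^*(L|_F)$.

Let $\mathcal A$ be the identity component of the closure of the group
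generated by a multiple of $(L|_{T_1},L|_F)$ in the abelian variety
$\operatorname{Pic}^0(T_1)_{\rm red}\times\operatorname{Pic}^0(F)$. Then
$\varphi^*$ and $\pi^*$ agree on $\mathcal A$. So the two maps from $F'$ to
the dual of $\mathcal A$, through $T_1$ and through $F$, differ by a
translation. The first has bounded degree. If $L|_F$ is not torsion, the
second has degree at least $\deg(F'\to F)\ge q$. Hence $L|_F$ is torsion.

\emph{Step 4: proof of} (2). By (1), $L$-trivial curves over $\fD$ have
finite covers which lift to $\bL$. So $S(\ell)\ne\emptyset$. If $W=B$, put
$Z'=E=B$ in this step.

For each component of $Z'$, choose a point $\ell\in\bL_{Z'}(\Omega)$ over its
generic point and a point $\ell'\in S(\ell)$. Let
$\mathcal R\subset\bL_{Z'}\times\bL_V$ be the closure over $k$ of the
$\mathbb G_m$-orbits of these pairs. By Lemma \ref{spec} (1), $\mathcal R$
consists of equivalent pairs and is proper over $\bL_{Z'}$. For $\ell$ over
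$\fD$, its fiber $\Phi(\ell)\subset S(\ell)$ is complete, hence finite. Since
$Z'$ is normal, $\mathcal R\to\bL_{Z'}$ is finite and universally open over a
neighborhood of such points. So every component of the preimage of a complete
irreducible curve over $\fD$ dominates that curve, and it maps to a point of
$\bL_V$. Thus $\Phi$ is constant on complete connected curves of $\bL_{Z'}$
over $\fD$.

Let $\ell_1,\ell_2\in\bL_E(\Omega)$ lie over the generic point of $E$ and have
equivalent images in $\bL_B$. We claim that $\Phi(\ell_1)=\Phi(\ell_2)$. This
is clear for $W=B$. Otherwise apply Lemma \ref{exist} with
$P=\overline{\bL}_X\times\bP^1$. We get a test germ with a lift
$\widetilde\Sigma\to\bL_Y$, such that two components of $D$ map to $\ell_1$
and $\ell_2$. Each component of $D$ has a limit point in $\bL_E$. Let $D_1$
be the part of $D$ where $\Phi$ of the limit point is $\Phi(\ell_1)$, and let
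$D_2$ be the rest. Suppose that $D_2\ne0$. By Proposition \ref{key} (2),
moves preserve the existence of the lift and the limit points. So $(*)$ gives
a complete connected curve in $\bL_{Z'}$ on which $\Phi$ is not constant.
This contradiction proves the claim.

By conjugation over $k$ and scaling, every point of $S(\ell)$ belongs to
$\Phi(\ell_1)$ for some $\ell_1$ over the generic point of $E$. By the claim,
these finite sets all coincide. This proves (2).

We note a consequence. The cardinality of $S(\ell)$ does not depend on
$\ell$, again by conjugation and scaling. Moreover,
\begin{enumerate}
\item[$(**)$] a specialization from $\ell$ to $\ell_0$, both over $\fD$,
induces a bijection $S(\ell)\to S(\ell_0)$.
\end{enumerate}
Indeed, up to scaling, the tuple of points of $S(\ell)$ is algebraic over the
image in $V$ of any one of them. The valuation is trivial on $k(V)$, hence on
the field of the tuple. So distinct points stay distinct.

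\emph{Step 5: proof of} (3) \emph{in Case} I. Let $r\ge1$. Let
$\mathcal R_1\subset W\times V$ be the closure of the equivalent pairs whose
first entry is a generic point of $W$ in $\fD$. By (1), (2) and $(**)$, it
contains all equivalent pairs over $\fD$ and is finite over a neighborhood of
$\fD$ in $W$. So for some $c_3$, the divisor $c_3p_1^*H-p_2^*H$ on
$\mathcal R_1$ has no base point over $\fD$. Hence, for maps
$\varphi:F\to W$ and $\psi:F\to V$ from a complete curve, with
$\varphi\sim\psi$ and with generic point over $\fD$,
\begin{equation}\label{height}
\deg\psi^*H\le c_3\deg\varphi^*H .
\end{equation}

Let $\Gamma\subset V_\Omega$ be an irreducible curve through a generic point
of $V$. Then $L\cdot\Gamma>0$. Take a smooth cover $\Gamma'\to\Gamma$ which
lifts to $\widetilde X$, and embed it in $X_\Omega\times\bP^3$. Apply Lemma
\ref{exist} with $E=0$. The set $\cF$ consists of the exceptional curves
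dominating $\Gamma'$. Choose a general parameter with all $\ord_Fs$ prime to
$p$. Let $C^+$ be the sum of the ends on curves of $\cF$. We arrange that
these ends meet $\cF$ over the generic point of $V$, and that they are so
numerous that $(C^+)^*(F)\ge\frac12\ord_Fs$ for $F\in\cF$. These properties
are preserved by base change and by Frobenius. After extracting a root of $s$
of order prime to $p$, we have $\ord_Fs=1$ for $F\in\cF$, by Abhyankar's
lemma.

Now make a move in which $Q$ consists of $2L\cdot F+1$ sections for each
$F\in\cF$, chosen after the Frobenius step. Let
$d=\sum_\cF\deg(F\to\Gamma)$, also computed after that step. It is
proportional to $q$. Proposition \ref{key} gives
$$\sum_j\bigl(A(w_j)+\Pi(N)\cdot C'_j\bigr)\le(2n+5)\,d\,(L\cdot\Gamma)+O(1),$$
and all terms on the left are non-negative. By part (5) of that proposition,
the $w_j$ of the ends in $C^+$ are centered in $\fD$. For these ends
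\eqref{super} gives
$$\Pi(H)\cdot C'_j\le w_j(\fe)+c_0\Pi(N)\cdot C'_j\le
\eta^{-1}\bigl(A(w_j)+\Pi(N)\cdot C'_j\bigr).$$
The sum of the left hand sides is at least $\frac12\sum_\cF f'^*H\cdot F$. By
part (5) and \eqref{height}, this is at least $d\,(H\cdot\Gamma)/2c_3$.
Letting $q\to\infty$, we get $H\cdot\Gamma\le c_4\,L\cdot\Gamma$, with $c_4$
independent of $\Gamma$.

Apply this to complete intersections. On $V$ we get
$H\cdot(H+tL)^{r-1}\le c_4\,L\cdot(H+tL)^{r-1}$ for all positive integers
$t$. If $\nu=\nu(L|_V)<r$, the left hand side has degree $\nu$ in $t$, and
the right hand side has smaller degree. Hence $L|_V$ is big.
\end{proof}

\section{Proof of Theorem}

We keep the notation and the assumptions of Proposition \ref{generic}. Let
$d$ be the cardinality of $S(\ell)$. By a \emph{section} we mean a section of
a multiple of $L$. For a section $\sigma$ on $V$ and for $\ell$ over $\fD$,
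put
$$\Nm(\sigma)(\ell)=\prod_{\ell'\in S(\ell)}\sigma(\ell').$$
We use two standard facts (cf.\ \cite{Ke}). A section on a reduced scheme has
a $p$-power which extends to a given thickening. A section on the
normalization $W^\nu$, which has equal values at points with the same image,
has a $p$-power which descends to $W$.

\begin{lem}\label{sections}
Fix finitely many points of $W\setminus\fD$. There is a section
$\sigma_0\ne0$ on $V$ with the following properties.
\begin{enumerate}
\item For every section $\sigma_1$ on $V$, a power of
$\Nm(\sigma_0\sigma_1)$ comes from a section on $W$.
\item Let $\varsigma$ be this section for $\sigma_1=1$, and let $W'$ be its
reduced zero set. Then $W'$ contains the given points and misses $\fD$. Every
section on $W'$ has a power which extends to $W$.
\item $W'$ is $L$-closed.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W_1$ be a component of $W^\nu$ with generic point in $\fD$. At that
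point $\Nm(\sigma)$ is invariant under conjugation, so a $p$-power of it is a
rational section on $W_1$. Specialize a generic $\ell$ to any point $\ell_0$
of $\bL_{W_1}$. By Lemma \ref{spec} (1), the points $\ell'\in S(\ell)$
specialize to points $\ell'_0\approx\ell_0$ of $\bL_V$. So the rational
section is regular, and its value at $\ell_0$ is the corresponding power of
\begin{equation}\label{value}
\prod\sigma(\ell'_0).
\end{equation}
If $\ell_0$ lies over $\fD$, this product is $\Nm(\sigma)(\ell_0)$ by $(**)$.
Otherwise the $\ell'_0$ lie over non-generic points of $V$. In that case the
product vanishes as soon as $\sigma$ vanishes at one of these points.

Choose $\sigma_0$ so that this happens at the given points, and at both
images of every generic point of $W^\nu\times_WW^\nu$ not over $\fD$. Since
$L|_V$ is big, we can also require that $\sigma_0$ vanishes on an effective
Cartier divisor $G$ with $m_0L|_V-G$ ample for some $m_0$. Extend by zero on
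the other components of $W^\nu$. The two pull-backs to the reduced fiber
product then agree. This proves (1) and the first part of (2).

On $V$, the product $\Nm(\sigma_0)$ has the factor $\sigma_0$, and the other
factors are integral. So $V'=(V\cap W')_{\rm red}$ contains $\Supp G$. Let
$\tau$ be a section on $W'$. By Fujita vanishing there is $j$ with
$H^1(V,I_{V'}(-jG+mL))=0$ for all $m\ge jm_0$. So, after replacing $\tau$ by
a power, $\tau|_{V'}$ extends to a section $\sigma$ on $V$.

Let $\ell_0$ lie over $W'$. A complete connected curve joining $\ell_0$ to
$\ell'_0$ lies over $W$. It lies over $W'$, because $\varsigma$ is constant
on it. Hence $\sigma(\ell'_0)=\tau(\ell'_0)=\tau(\ell_0)$, and \eqref{value}
equals $\tau(\ell_0)^d$. Take $\Nm(\sigma)$ on the components $W_1$ as above,
and $\tau^d$ on the other components, which lie over $W'$. A power of this
descends to $W$, and (2) follows.

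We prove (3). If $W=B$, use the ideals $(\varsigma^\gamma)$. Otherwise take
$\fb,\alpha,\beta,\gamma$ for $W$. Apply Fujita vanishing on the blow-up of
$\fb$. For a fixed large $j$ and all $m\ge j\beta$, the sheaf
$\fb^j(j(\alpha+1)H+mL)$ has no $H^1$ and is globally generated. Extend a
power of $\varsigma$ to a section $\tilde\varsigma$ on the subscheme defined
by $\fb^j$. Let $\fb'$ be the ideal generated by $\fb^j$ and
$\tilde\varsigma^{j\gamma}$. It has zero set $W'$ and lies in
$I_{W'}^{j\gamma}$. By the vanishing, $\fb'(j(\alpha+1)H+mL)$ is globally
generated for large $m$. Since $(\alpha+1)/\gamma$ is arbitrarily small, $W'$
is $L$-closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1.} In the setting of \ref{setting}, let $y\in B$ be a point of
rank at least $r_0$. Start from $W=B$. As long as $y$ does not have maximal
rank in $W$, replace $W$ by a set $W'\ni y$ given by Lemma \ref{sections}.
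This process stops. We obtain an $L$-closed set $W$ in which $y$ has maximal
rank, and such that every section on $W$ has a power extending to $B$. Apply
Lemma \ref{sections} to the type of $y$. We get a section on $B$ which does
not vanish at $y$. So all points of the stable base locus of $L$ have rank
less than $r_0$. In particular $L$ is semi-ample if $r_0=0$.

\emph{Step 2: case} (ii). We replace $L$ by multiples freely. As in Step 3 of
the proof of Proposition \ref{generic}, the abundance of $L$ and Lemma
\ref{descent} give $X\leftarrow\widetilde X\to B$ such that $L$ comes from a
nef and big line bundle on $B$. We may assume that $N-\frac12L$ is nef.

Given such a $B$, choose a very ample $H$ and $m$ such that $\Bs|mL-H|$ is
the augmented base locus of $L$ on $B$. The products of sections of $mL-H$
and of $H$ are sections of $mL$ on $X$. Let $\fe$ be their base ideal on $X$.
Its pull-back to $\widetilde X$ is that of the base ideal of $|mL-H|$. Hence
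$2mN-H-\fe$ is nef. If $V(\fe)$ contains no lc center, we are done by Step 1
with $r_0=0$. Otherwise let $r_0$ be the largest rank of an lc center in
$V(\fe)$. By induction on $r_0$, it suffices to find another $B$ for which
$V(\fe)$ contains no lc center of rank $\ge r_0$.

For each of the finitely many lc centers of rank $\ge r_0$, choose
$z\in B(\Omega)$ equivalent to a generic point of it. By Step 1, the class of
$z$ misses the stable base locus. Take $m$ so divisible that $\Bs|mL|$ is the
stable base locus, that $|mL|$ is birational, and that the fibers of
$B\setminus\Bs|mL|\to\bP(H^0(mL))$ through the points $z$ are as small as
possible. Let $\widetilde B$ be the normalized graph of $|mL|$, and let
$\rho:\widetilde B\to B_0$ be the Stein factorization of its map to
projective space. Write $mL\sim\rho^*H_0+G$, where $H_0$ is ample and $G$ is
the fixed part.

We claim that the fiber of $\rho$ through $z$ lies in the class of $z$. It is
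enough to show that an irreducible curve $\Gamma$ in this fiber which meets
the class is $L$-trivial. The generic point of $\Gamma$ lies over a point
$y\in B$ of rank $\ge r_0$. By the choice of $m$, every ratio of sections on
$B$ which is defined on $\Gamma$ is constant there. Take $W$ and $V$ for $y$
as in Step 1. Since $L|_V$ is big, every $g\in k(V)$ is a ratio of sections.
Let $\ell$ lie over the generic point of $\Gamma$. By Lemma \ref{sections}
(1), we get $\prod_{\ell'\in S(\ell)}g(\ell')\in\Omega$. Applying this to
$g+c$ for all $c\in k$, we see that each $g(\ell')$ is in $\Omega$. So the
generic point of $\Gamma$ is equivalent to an $\Omega$-point, and
$L\cdot\Gamma=0$ by Lemma \ref{spec} (2). This proves the claim.

Thus the classes of the points $z$ map into
$U=B_0\setminus\rho(\Supp G)$. By Lemma \ref{descent}, there is a
modification $B'\to B_0$, isomorphic over $U$, on which
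$mL\sim_\bQ H_0+G'$ with $G'\ge0$ supported outside $U$. So the augmented
base locus of $L$ on $B'$ misses $U$. Hence $B'$ has the required property.

\emph{Step 3: case} (i). Take $b\gg0$ and put $M=bL-(K_X+\Delta)$. Then $M-L$
is nef, and so is $tM-(K_X+\Delta)$ for $t\ge b$. By case (ii), $M$ is
semi-ample. In the same way $M+L$ is semi-ample. These two divisors are
trivial on the same curves, so they define the same contraction $X\to B$.
Therefore a multiple of $L$ descends to $B$. After replacing $L$ by a large
multiple, $N=L-(K_X+\Delta)$ is the pull-back of an ample $\bQ$-divisor on
$B$. We are in the setting of \ref{setting} with $\widetilde X=X$,
$\fe=\cO_X$ and $r_0=0$. By Step 1, $L$ is semi-ample.
\end{proof}

Corollary \ref{rf} follows from case (i), since $bL-(K_X+\Delta)$ is nef and
log big for $b\ge a$. Corollary \ref{ab} follows from case (ii), applied to a
Cartier multiple of $K_X+\Delta$, since a klt pair has no lc center.

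\end{document}
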